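\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\tl}{\tilde}
\newcommand{\dbar}{\bar\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\title[Newton's method and Siegel disks for H\'enon maps]
{Newton's method and Siegel disks for\\ complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

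\begin{document}

\begin{abstract}
We give a short proof of the theorem of Gaidashev, Radu and Yampolsky that the
golden-mean Siegel disk of a strongly dissipative quadratic H\'enon map is
bounded by a Jordan curve. The proof is a Newton iteration over quasiconformal
deformations of a quadratic polynomial.

It needs neither renormalization nor a computer, and it applies to every
rotation number of bounded type.
\end{abstract}
\maketitle

\section{Introduction}

The quadratic H\'enon maps are the automorphisms of $\C^2$ given by
\[
H_{c,a}(x,y)=(x^2+c+ay,\,ax),\qquad a\neq0 .
\]
Let $K^+$ denote the set of points with bounded forward orbit. The multipliers
$\lambda,\mu$ at a fixed point determine the map up to affine conjugacy, and we
denote it by $H_{\lambda,\mu}$. Throughout the paper $\lambda=e^{2\pi i\theta}$
and $0<|\mu|<1$. We work in the coordinates in which
\begin{equation}\label{eq:H}
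H_{\lambda,\mu}(x,y)=\Big(\lambda x+(x+y)^2,\ \mu y-\frac{\mu}{\lambda}(x+y)^2\Big).
\end{equation}
(Along the orbits of \eqref{eq:H} the function $u=(1-\mu/\lambda)(x+y)$ obeys
the H\'enon recursion $u_{j+1}=u_j^2+(\lambda+\mu)u_j-\lambda\mu u_{j-1}$.)
As $\mu\to0$, the dynamics on the line $y=0$ becomes that of
\[
P(z)=\lambda z+z^2 .
\]

When $\theta$ is Diophantine, the component of the interior of $K^+$ which
contains the fixed point is a \emph{Siegel cylinder}: it is the image of an
injective holomorphic map $\Phi:\D\times\C\to\C^2$ with
$H_{\lambda,\mu}(\Phi(x,y))=\Phi(\lambda x,\mu y)$, see \cite{BS,MNTU}. The
\emph{Siegel disk} is $\Delta=\Phi(\D\times\{0\})$, and its boundary is
$\partial\Delta=\overline\Delta\setminus\Delta$.

Our purpose is to give a simple proof of the following two theorems of
Gaidashev, Radu and Yampolsky \cite{GRY}.

\begin{thmx}\label{thm:A}
Let $\theta=(\sqrt5-1)/2$. For all sufficiently small $\mu\ne0$, the boundary of
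the Siegel disk of $H_{\lambda,\mu}$ is a Jordan curve.
\end{thmx}

\begin{thmx}\label{thm:B}
For these maps, $\Phi(\cdot,0)$ extends to a homeomorphism
$\overline\D\to\overline\Delta$ whose restriction to the unit circle is not of
class $C^1$.
\end{thmx}

The proof in \cite{GRY} rests on the hyperbolicity of golden-mean
renormalization. Gaidashev and Yampolsky \cite{GY} established this with
computer assistance, and extended it to pairs of two-dimensional maps. The proof
also draws on McMullen's convergence theorem \cite{Mc} and on cylinder
renormalization \cite{Ya}. For the other eventually periodic rotation numbers,
the result of \cite{GRY} is conditional on a hyperbolicity hypothesis. In one
variable, hyperbolicity of a different renormalization operator, and with it the
stability of Siegel maps of periodic type, was later proved by Dudko, Lyubich
and Selinger \cite{DLS}. Renormalization has also been used to show that the
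curve in Theorem~\ref{thm:A} is not smooth \cite{YY}, and need not be a
quasicircle \cite{Yang}.

We use none of these results. Our one input from holomorphic dynamics is the
classical theorem that a quadratic Siegel disk of bounded type is a quasidisk
with the critical point on its boundary. The other tools are Koebe's theorem,
the Hahn--Banach theorem, and standard facts about quasiconformal maps.

The idea is to solve $H\circ G\approx G\circ f$ by Newton's method, with two
unknowns. The first is a quasiconformal conjugate $f$ of $P$, holomorphic in a
thin neighborhood of its closed Siegel disk. The second is a holomorphic map $G$
from this neighborhood to $\C^2$. The critical point and the small divisors are
both carried by $f$. A Newton step replaces $G$ by a perturbation of
$G\circ f^M$. Since $DH^M$ has nearly rank one, the remaining error can be
absorbed into a perturbation of $f$ (\S\ref{sec:models}), and this perturbation
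is realized by a quasiconformal deformation (\S\ref{sec:deform}). The resulting
losses are polynomial in $M$ and in the inverse width of the neighborhood, and
quadratic convergence easily overcomes them (\S\ref{sec:proof}).

Several ingredients are borrowed. The iteration is of KAM type. It exploits the
approximate invariance of the tangent vector, as in \cite{LGJV}, and it updates
the inverse of the linearized operator along with the solution, following Moser
\cite{Mo} and Hald \cite{Ha}. The super-exponential collapse of high iterates to
one-dimensional maps is familiar from de Carvalho, Lyubich and Martens
\cite{CLM}; our way of recording it is modeled on the shift equivalence of
Williams \cite{Wi}. Solving $g=y\circ f-f'y$ by pulling back Beltrami
coefficients comes from \cite{Ly,ALM}. The area argument for the Poincar\'e
series goes back to Sullivan \cite{Su}, and inequality \eqref{eq:dom} is of the
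kind studied by Luecking \cite{Lu}.

Recall that $\theta$ is of \emph{bounded type} if its continued fraction digits
are bounded, or equivalently if $\inf_{j\ge1}j|\lambda^j-1|>0$. We prove:

\begin{thmx}\label{thm:C}
For every $\theta$ of bounded type there exists $\delta>0$ such that the
following statements hold for $H=H_{\lambda,\mu}$ when $0<|\mu|<\delta$:
\begin{itemize}
\item[(I)] there is a continuous injective map $\phi:\overline\D\to\C^2$,
holomorphic in $\D$, with $\phi(0)=0$ and $H(\phi(z))=\phi(\lambda z)$;
\item[(II)] the restriction of $\phi$ to the unit circle is not of class $C^1$;
\item[(III)] up to a rotation of $\D$, the map $\phi|_\D$ equals
$\Phi(\cdot,0)$. In particular, $\partial\Delta=\phi(\partial\D)$ is a Jordan
curve.
\end{itemize}
\end{thmx}

Theorems \ref{thm:A} and \ref{thm:B} are the golden-mean case. Theorem
\ref{thm:C} also removes the hyperbolicity hypothesis from the results of
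\cite{GRY} on Siegel boundaries of quadratic H\'enon maps with eventually
periodic rotation numbers. We make no claim about convergence of
renormalizations, or about other maps in the stable manifold studied there.

\section{One-dimensional models and their orbits}\label{sec:models}

Fix $\theta$ of bounded type. The letter $C$ stands for positive constants which
depend only on $\theta$ and may change from one occurrence to the next. We write
$\D_r=\{|z|<r\}$ and $\|\cdot\|$ for the supremum norm.

\begin{thm}[Douady, Ghys, Herman, \'Swi\c{a}tek; see \cite{Do,Sw,Za}]
There is a quasiconformal homeomorphism $\psi$ of $\C$, conformal in $\D$, such
that $\psi(0)=0$, $\psi(1)=-\lambda/2$, and $P(\psi(z))=\psi(\lambda z)$ for
$|z|\le1$.
\end{thm}

Set $D_P=\psi(\D)$. Since $|P(z)|\ge|z|(|z|-1)$, we have $D_P\subset\D_2$, and
$P^{-1}(\D_r)\subset\D_r$ for $r\ge2$.

We recall the facts we need about the Beltrami equation (\cite{AB},
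\cite[Ch.~V]{Ah}). Let
\[
\cC\sigma(w)=\frac1\pi\int\frac{\sigma(\zeta)}{w-\zeta}\,dA(\zeta)
\]
be the Cauchy transform, so that $\dbar\,\cC\sigma=\sigma$. For
$\nu\in L^\infty$ vanishing outside $\D_4$, put $y_\nu=\cC\nu-\cC\nu(0)$. The
supremum and the $\frac12$-H\"older constant of $y_\nu$ are at most $C\|\nu\|$.
If $\|\nu\|<1$, there is a unique quasiconformal map $Y_\nu$ with Beltrami
coefficient $\nu$ such that $Y_\nu(0)=0$ and $Y_\nu-\id$ is bounded. It depends
holomorphically on $\nu$, and its derivative at $\nu=0$ is $\nu\mapsto y_\nu$.
There is an absolute constant $\kappa\in(0,\frac1{10})$ such that
\begin{equation}\label{eq:AB1}
|Y_\nu-\id|\le\tfrac1{10}\quad\text{and}\quad
\|\partial Y_\nu-1\|_{L^4}\le1\qquad\text{when }\|\nu\|\le\kappa .
\end{equation}
For $\|\nu\|\le\kappa/2$, Cauchy estimates in $\nu$ then give, uniformly on $\C$,
\begin{equation}\label{eq:AB2}
|Y_\nu-\id-y_\nu|\le C\|\nu\|^2,\qquad
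\big|\,\partial_\tau Y_{\nu+\tau\nu_1}|_{\tau=0}-y_{\nu_1}\big|
\le C\|\nu\|\,\|\nu_1\| .
\end{equation}

For a function $g$ holomorphic in an open set $V$, let
\[
[g]_V=\sup_{u\ne u'\in V}\frac{|g(u)-g(u')-g'(u')(u-u')|}{|u-u'|^2}.
\]
If $g$ is holomorphic and bounded in the $t$-neighborhood of $V$, then
$[g]_V\le C\|g\|/t^2$. (Treat $|u-u'|<t/2$ and $|u-u'|\ge t/2$ separately.)

\begin{defn}
Let $X=Y_\nu$, where $\nu$ vanishes on $D_P$ and outside $\D_3$. Put
\[
f=X\circ P\circ X^{-1},\qquad D=X(D_P),\qquad V(t)=\{w:\dist(w,D)<t\}.
\]
We call $f$, together with $X$, a \emph{model of width $s>0$} if $f$ is
holomorphic in $V(s)$ and
\[
\|\nu\|+[f-P]_{V(s)}\le\kappa-s .
\]
We denote by $\cH(t)$ the space of bounded holomorphic functions in $V(t)$ which
are $O(w^2)$ at the origin.
\end{defn}

Let $f$ be a model of width $s$. Then
$V(s)\subset\D_{2.2}\subset X(\D_3)\subset\D_4$. The map $\chi=X\circ\psi$ is
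conformal in $\D$, and $f(\chi(z))=\chi(\lambda z)$ for $|z|\le1$. Being
normalized and uniformly quasiconformal, $X^{\pm1}$ and $\chi^{\pm1}$ are
H\"older continuous on bounded sets, uniformly over all models. The point
$c_0=\chi(1)$ is critical for $f$, and we set $c_j=\chi(\lambda^{-j})$, so that
$f(c_j)=c_{j-1}$. The bound on $[f-P]$, applied to the pairs $(u,u')$ and
$(u',u)$, shows that in $V(s)$
\begin{equation}\label{eq:taylor}
[f]_{V(s)}\le2,\qquad |u-u'|\le|f'(u)-f'(u')|\le3|u-u'| .
\end{equation}
In particular, $|w-c_0|\le|f'(w)|\le14$ there.

\begin{lem}\label{lem:orbit}
There is $C_0=C_0(\theta)\ge1$ with the following property. Let $f$ be a model
of width $s$, let $N\ge2$, and let $t\le sN^{-C_0}$. For $w\in V(t)$ and
$0\le i<k\le N$ we have $f^k(w)\in V(N^{C_0}t)$ and
\[
N^{-C_0}\min_{i\le j<k}|w-c_j|\ \le\ |(f^{k-i})'(f^i(w))|\ \le\ N^{C_0}.
\]
\end{lem}

\begin{proof}
The exponent $C_0$ is chosen last. Take $z\in\overline\D$ with
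$|w-\chi(z)|<t$, and put $w_j=\chi(\lambda^jz)$. Since $\theta$ is of bounded
type and $\chi^{-1}$ is H\"older, there is $\alpha=\alpha(\theta)$ such that
$|w_j-c_0|\ge N^{-\alpha}$ for all $j\in[0,N)$ with at most one exception. Call
the indices which satisfy this inequality \emph{regular}. Put
$\eta=N^{-\alpha-1}/20$, and choose $\beta=\beta(\theta)$ so that
$|\chi(\zeta)-\chi(\zeta')|\le\eta$ whenever $\zeta,\zeta'\in\overline\D$ and
$|\zeta-\zeta'|\le N^{-\beta}$. By \eqref{eq:taylor}, if $u,u'\in V(s)$ are
within $\eta$ of $w_j$, then both $f'(u)$ and $(f(u)-f(u'))/(u-u')$ are within
$10\eta$ of $f'(w_j)$.

We claim that for every interval $I\subset[0,N)$,
\begin{equation}\label{eq:prod}
N^{-C}\le\prod_{j\in I\text{ regular}}|d_j|\le N^C
\qquad\text{whenever }|d_j-f'(w_j)|\le10\eta .
\end{equation}
As $|f'(w_j)|\ge20N\eta$ for regular $j$, any two such products differ by a
factor of at most $4$. So we may take $d_j=f'(\chi(r\lambda^jz))$ with
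$r=1-N^{-\beta}$. Since $|f'(\chi(\zeta))|=|\chi'(\lambda\zeta)/\chi'(\zeta)|$,
the product over all $j\in I$ telescopes, and it lies between $N^{-C}$ and $N^C$
by Koebe's theorem. The exceptional factor, if there is one, is at most $14$ and
at least $|\chi(r\lambda^jz)-\chi(1)|\ge N^{-C}$. This proves \eqref{eq:prod}.

By \eqref{eq:prod} and induction on $k\le N$, the iterate $f^k$ maps the disk of
radius $t$ about $w_0$ into the disk of radius $14N^Ct$ about $w_k$. Here $C_0$
is taken so large that $14N^Ct\le\min(s,\eta)$. This gives the inclusion and the
upper bound. For the lower bound it remains to show that the exceptional index
$j$ satisfies
\[
|f^j(w)-c_0|\ge N^{-C}|w-c_j| .
\]
If $|\lambda^jz-1|>N^{-\beta}$, then $|w_j-c_0|\ge N^{-C}$, and this suffices
when $C_0$ is large. Otherwise both $c_{j-l}$ and $f^l(w)$ are within $\eta$ of
$w_l$ for every $l<j$. Then $(f^j(w)-c_0)/(w-c_j)$ is a product of difference
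quotients of $f$ at regular indices, and \eqref{eq:prod} applies.
\end{proof}

The next lemma will convert the error in the Newton step into a perturbation $g$
of the model.

\begin{lem}\label{lem:div}
Let $f$ be a model of width $s$, let $M\ge1$, and let $t\le s(M+1)^{-C_0}$. For
every $\gamma\in\cH(t)$ there are $\xi,g\in\cH(t/20)$ of norm at most
$t^{-C}\|\gamma\|$ such that
\begin{equation}\label{eq:div}
\gamma=\xi\circ f-(f'\circ f^M)\,\xi+((f^M)'\circ f)\,g .
\end{equation}
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:orbit} with $N=M+1\le1/t$. Define
\[
\xi_{M-1}=\gamma(c_M),\qquad
\xi_{k-1}=\gamma(c_k)+f'(f^M(c_k))\,\xi_k\quad(1\le k<M).
\]
A product of consecutive coefficients $f'(f^M(c_k))$ is the derivative of an
iterate at a point of $\partial D$, so $|\xi_k|\le t^{-C}\|\gamma\|$. The
function $u(w)=w^2(f^M)'(w)$ vanishes at $c_0,\dots,c_{M-1}$, and
$|u'(c_k)|\ge t^C$ at these points by the lower bound in Lemma~\ref{lem:orbit}.
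Hence
\[
\xi(w)=\sum_{k<M}\frac{\xi_k\,u(w)}{u'(c_k)(w-c_k)}
\]
belongs to $\cH(t)$ and satisfies $\xi(c_k)=\xi_k$. By the Schwarz lemma,
$\|\xi\|\le t^{-C}\|\gamma\|$.

The function $F=\gamma-\xi\circ f+(f'\circ f^M)\xi$ belongs to $\cH(t/20)$. It
vanishes at $c_1,\dots,c_M$; at $c_M$ this is because $f'(c_0)=0$. Thus
$|F(w)|\le t^{-C}\|\gamma\|\min_{1\le k\le M}|w-c_k|$, again by the Schwarz
lemma. Set $g=F/((f^M)'\circ f)$ and use the lower bound in
Lemma~\ref{lem:orbit} with $i=1$ and $k=N$.
\end{proof}

\section{Quasiconformal deformations of models}\label{sec:deform}

Let $f$ be a model of width $s$. We call $\nu\in L^\infty$ \emph{admissible} if
it vanishes on $D$ and outside $X(\D_3)$. The first variation of $f$ under
conjugation by $Y_\nu$ is
\[
L\nu=y_\nu\circ f-f'y_\nu .
\]
This function is bounded by $C\|\nu\|$ in $V(s)$ and is $O(w^2)$ at the origin.
Moreover,
\begin{equation}\label{eq:dbar}
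\dbar L\nu=f'\cdot(f^*\nu-\nu),\qquad\text{where }
f^*\nu=(\nu\circ f)\,\overline{f'}/f' .
\end{equation}
So $L\nu$ is holomorphic in an open subset of $V(s)$ exactly when $f^*\nu=\nu$
there.

\subsection{Solving the linearized equation: counting visits}
Fix $0<t\le s$, and let
\[
\Sigma=V(t)\setminus V(t/8),\qquad v(w)=\#\{k\ge0:f^k(w)\in\Sigma\}.
\]

\begin{lem}\label{lem:visits}
We have $\int_\Sigma v^{1/2}\,dA\le t^{-C}$.
\end{lem}

\begin{proof}
For $z\notin\overline{D_P}$ let $d(z)=\dist(z,D_P)$, and consider the Poincar\'e
series
\[
S(z)=\sum_{k\ge0}\ \sum_{P^k(\zeta)=z}|(P^k)'(\zeta)|^{-2}.
\]
Its integral over a set $B$ equals $\sum_k\area P^{-k}(B)$. The preimages of the
disk $\{|z-10|<1\}$ are pairwise disjoint and lie in $\D_{11}$, so
$S(z_*)<\infty$ at some point $z_*$ of this disk.

The critical orbit of $P$ lies in $\overline{D_P}$. Hence all branches of
$P^{-k}$ are univalent in the disk of radius $d(z)$ about $z$, and by Koebe's
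theorem $S(z)/S(z')$ lies between $1/C$ and $C$ when $|z-z'|\le d(z)/2$. A point
$z\in\D_3\setminus\overline{D_P}$ can be joined to $z_*$ by $C(1+|\log d(z)|)$
such steps, because $\psi$ is quasisymmetric. (Move $\psi^{-1}(z)$ radially,
multiplying its distance to $\D$ at each step by a fixed factor close to $1$,
and then along a circle.) It follows that $S(z)\le Cd(z)^{-C}$ for such $z$.

The set $\Sigma_0=X^{-1}(\Sigma)$ lies in $\D_3$, and $d\ge t^C$ on it.
Therefore
\[
\int_\C v\circ X\,dA=\sum_k\area P^{-k}(\Sigma_0)=\int_{\Sigma_0}S\,dA\le t^{-C}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:AB1},
\[
\int_\Sigma v^{1/2}\,dA\le\int_{\Sigma_0}(v\circ X)^{1/2}|\partial X|^2\,dA
\le t^{-C}.\qedhere
\]
\end{proof}

\subsection{Solving the linearized equation: enlarging the domain}

\begin{lem}\label{lem:sweep}
Let $0<t\le s$ and $g\in\cH(t)$. There exist an admissible $\nu$ and
$g_1\in\cH(s)$, both of norm at most $t^{-C}\|g\|$, such that
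\[
g=L\nu+g_1\quad\text{in }V(t/8).
\]
If $X=\id$, one can take $g_1=0$.
\end{lem}

\begin{proof}
We first write $g$ as the Cauchy transform of a density which is summable along
orbits. Choose a cutoff function $\varrho$ equal to $1$ in $V(t/2)$ and to $0$
outside $V(3t/4)$, with $|\nabla\varrho|\le C/t$. Then $g=\cC(g\,\dbar\varrho)$
in $V(t/2)$.

Let $q$ be a finite linear combination of the functions
$\zeta\mapsto1/(w-\zeta)$ with $w\in V(t/8)$. If $\zeta$ lies in the support of
$\dbar\varrho$, then the disk $B$ of radius $t/8$ about $\zeta$ is contained in
$\Sigma$. Subharmonicity of $|q|^{1/5}$ in $B$, H\"older's inequality and
Lemma~\ref{lem:visits} give
\begin{equation}\label{eq:dom}
|q(\zeta)|\le\Big(\frac1{\area B}\int_B|q|^{1/5}\Big)^5
\le\frac1{(\area B)^5}\Big(\int_B v^{1/2}\Big)^4\int_B\frac{|q|}{v^2}
\le t^{-C}\int_\Sigma\frac{|q|}{v^2}.
\end{equation}
So the functional $q\mapsto\int q\,g\,\dbar\varrho\,dA$ has norm at most
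$t^{-C}\|g\|$ with respect to $L^1(\Sigma,v^{-2}dA)$. By the Hahn--Banach theorem
it is represented by a function $\sigma$, vanishing outside $\Sigma$, with
\[
|\sigma|\le t^{-C}\|g\|\,v^{-2}\ \text{ on }\Sigma,\qquad
\cC\sigma=g\ \text{ in }V(t/8).
\]

Now let $U=V(s)$. Set $\nu=0$ outside $U$, and for $w\in U$ put
\[
\nu(w)=-\sum_k\big((f^k)^*(\sigma/f')\big)(w),
\]
where the sum is over those $k\ge0$ for which $w,\dots,f^k(w)\in U$. Along almost
every orbit $v$ is finite, and it drops by one between successive visits to
$\Sigma$. Also $|f'|\ge t/8$ on $\Sigma$. Hence
\[
\|\nu\|\le t^{-C}\|g\|\sum_{j\ge1}j^{-2}.
\]
Orbits in $D$ never meet $\Sigma$, so $\nu$ is admissible. In $U$ we have
$f^*\nu-\nu=\sigma/f'$, that is, $\dbar L\nu=\sigma$. Thus $g_1=\cC\sigma-L\nu$
is holomorphic in $U$, and it has the required properties.

If $X=\id$, take $U=\C$ instead. Then $\nu$ still vanishes outside $\D_3$. The
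function $g_1$ is entire, is $O(|w|)$ at infinity, and is $O(w^2)$ at the
origin. Hence $g_1=0$.
\end{proof}

\begin{defn}
Let $R\ge1$. A model of width $s$ is \emph{$R$-solvable} if every $g\in\cH(s)$
coincides in $V(s/256)$ with $L\nu$ for some admissible $\nu$ with
$\|\nu\|\le R\|g\|$.
\end{defn}

By Lemma~\ref{lem:sweep}, the polynomial $P$ is an $s^{-C}$-solvable model of
any width $s\le\kappa$. The same lemma shows that for an $R$-solvable model of
width $s$, and for $t\le s/32$, every $g\in\cH(t)$ can be written as
\begin{equation}\label{eq:solve}
g=L\nu\ \text{ in }V(t/8),\qquad \nu\text{ admissible},\quad
\|\nu\|\le Rt^{-C}\|g\| .
\end{equation}

\subsection{Stability of models}
A tilde on $V$, $\cH$ or $L$ refers to the model $\tl f$.

\begin{prop}\label{prop:deform}
There is $C_1=C_1(\theta)$ with the following property. Let $f$ be an
$R$-solvable model of width $s$, let $t\le10^{-4}s$, and let $g\in\cH(100t)$
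satisfy $\|g\|\le(t/R)^{C_1}$. Then there is a quasiconformal map $Y$ with
$|Y-\id|\le Rt^{-C}\|g\|$ such that:
\begin{itemize}
\item[1)] the map $\tl f=Y\circ f\circ Y^{-1}$ is holomorphic in $V(10t)$, and
$|\tl f-f-g|\le R^2t^{-C}\|g\|^2$ there;
\item[2)] with $\tl X=Y\circ X$, it is an $Rt^{-C}$-solvable model of width $t$.
\end{itemize}
\end{prop}

\begin{proof}
The constants $C$ below do not depend on $C_1$, which is chosen last. By
\eqref{eq:solve} we have $g=L\nu$ in $V(12t)$ with $\|\nu\|\le Rt^{-C}\|g\|$.
Put $Y=Y_\nu$. Then $|Y-\id|\le C\|\nu\|\le t/100$. By \eqref{eq:dbar},
$f^*\nu=\nu$ in $V(12t)$, so $\tl f$ is holomorphic in $Y(V(12t))$. For
$w\in V(11t)$, formulas \eqref{eq:AB2} and \eqref{eq:taylor} give
\begin{align*}
\tl f(Y(w))=Y(f(w))&=f(w)+f'(w)y_\nu(w)+g(w)+O(\|\nu\|^2)\\
&=(f+g)(Y(w))+O\big(\|\nu\|^2+\|\nu\|\,\|g\|/t\big).
\end{align*}
This proves 1). In particular $|\tl f-f|\le2\|g\|$ in $V(10t)$, so
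$[\tl f-f]_{V(2t)}\le C\|g\|/t^2$. The norm of the Beltrami coefficient of
$\tl X$ exceeds that of $X$ by at most $\|\nu\|$. These two increments add up to
less than $s-t$, and $\tl V(t)\subset V(2t)$. Hence $\tl f$ is a model of
width $t$.

To prove solvability, take $g_1\in\tl\cH(t)$ with $\|g_1\|=1$. Since
$V(t/2)\subset\tl V(t)$, we can use \eqref{eq:solve} for the old model $f$ to
write $g_1=L\nu_1$ in $V(t/16)$, with $\|\nu_1\|\le Rt^{-C}$. We transport
$\nu_1$ to the new model by means of the maps
\[
Z_\tau=Y_{\nu+\tau\nu_1}\circ Y^{-1}.
\]
By the chain rule, the Beltrami coefficient of $Z_\tau$ is $\tau\tl\nu+O(\tau^2)$
in $L^\infty$, where $\tl\nu$ is admissible for $\tl f$ and
$\|\tl\nu\|\le2\|\nu_1\|$. Both $\nu$ and $\nu_1$ are $f$-invariant in $V(t/16)$.
So the coefficient of $Z_\tau$, and hence $\tl\nu$, is $\tl f$-invariant in
$Y(V(t/16))\supset\tl V(t/32)$. Thus
\[
r=g_1-\tl L\tl\nu\in\tl\cH(t/32).
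\]

We have $y_{\tl\nu}\circ Y=\partial_\tau Y_{\nu+\tau\nu_1}|_{\tau=0}$. By
\eqref{eq:AB2} and the H\"older continuity of $y_{\tl\nu}$, this implies
$|y_{\tl\nu}-y_{\nu_1}|\le C\|\nu\|^{1/2}\|\nu_1\|$. Together with the bounds on
$\tl f-f$ and its derivative, it yields
\[
\|r\|=\sup_{\tl V(t/32)}|L\nu_1-\tl L\tl\nu|\le(R/t)^C\|g\|^{1/2}.
\]
Now apply Lemma~\ref{lem:sweep} to $\tl f$ and $r$. For $C_1$ large, it gives an
admissible $\nu_2$ and $g_2\in\tl\cH(t)$, both of norm at most $1/2$, such that
\[
g_1=\tl L(\tl\nu+\nu_2)+g_2\quad\text{in }\tl V(t/256).
\]
Repeating this with $g_2$ in place of $g_1$, and summing a geometric series, we
see that $\tl f$ is $(4Rt^{-C}+1)$-solvable.
\end{proof}

\section{Proof of Theorem C}\label{sec:proof}

\subsection{The H\'enon map has approximate solutions of every order}
Let $H$ be given by \eqref{eq:H}. Its first and second derivatives are bounded
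on bounded sets, uniformly in $\mu$. We use the Euclidean norm for vectors and
the operator norm for matrices. Set
\[
s_n=e^{-n^4},\qquad \eps_n=e^{-(3/2)^n},
\]
and write $O^*(x)$ for a quantity bounded by $e^{Cn^6}x$. The index $n$ is always
large, depending only on $\theta$. Note that $O^*(\eps_n^2)$ is then smaller than
$\eps_{n+1}$, and $O^*(\eps_n)$ is smaller than any fixed power of $s_{n+1}$.

For a model $f$ of width $s=s_n$ and a real number $j\ge0$, put
$V_j=V(se^{-jn^2})$. By Lemma~\ref{lem:orbit}, for $k\le10\cdot4^n$,
\begin{equation}\label{eq:domains}
f^k(V_{j+1/2})\subset V(se^{-jn^2}/2),\qquad
|(f^k)'|\le e^{n^2}\ \text{ in }V_{1/2}.
\end{equation}
This justifies the compositions below. It also shows that Cauchy estimates cost
only a factor $O^*(1)$ when we pass from one of these domains to the next. Given
a holomorphic map $G:V(s)\to\C^2$, we introduce the error and the derivative
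cocycle
\[
E=H\circ G-G\circ f,\qquad
A_k=DH(G\circ f^{k-1})\cdots DH(G\circ f)\,DH(G),
\]
where $A_0$ is the identity.

\begin{defn}
An \emph{approximate solution of order $n$} consists of an $e^{n^6}$-solvable
model $f$ of width $s=s_n$, a holomorphic map $G:V(s)\to\C^2$ with $G(0)=0$ and
$|G|\le4-s$, and an integer $1\le M\le4^n$, such that in $V_1$:
\begin{itemize}
\item[(a)] $|E|\le\eps_n$, and $E=O(w^2)$ at the origin;
\item[(b)] $|A_k|\le s^{-3}$ for $k\le M$;
\item[(c)] $|A_M-(G'\circ f^M)\,\omega|\le\eps_n$ for some holomorphic row vector
$\omega$ with $|\omega|\le1/s$.
\end{itemize}
\end{defn}

Condition (c) says that $A_M$ nearly has rank one, with image tangent to the
curve $G$.

We will use two elementary remarks on the cocycle. First, differentiating the
definition of $E$ gives $A_1G'=(G\circ f)'+E'$, and hence by induction
\begin{equation}\label{eq:tangent}
A_kG'=(G\circ f^k)'+\sum_{i<k}(A_{k-1-i}\circ f^{i+1})\,(E\circ f^i)' .
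\end{equation}
Second, suppose that in a product of $k$ matrices all products of consecutive
factors have norm at most $\Lambda\ge1$. If each factor is changed by at most
$\eta$, then expanding the new product shows that it differs from the old one by
at most
\begin{equation}\label{eq:perturb}
\Lambda\big((1+\Lambda\eta)^k-1\big).
\end{equation}

\begin{prop}\label{prop:step}
Let $n$ be large, and let $(f,G,M)$ be an approximate solution of order $n$. Then
there is an approximate solution $(\tl f,\tl G,4M)$ of order $n+1$, with
$\tl X=Y\circ X$, such that
\begin{equation}\label{eq:close}
Y=\id+O^*(\eps_n),\qquad \tl G\circ Y=G\circ f^M+O^*(\eps_n)\ \text{ on }\overline D .
\end{equation}
\end{prop}

\begin{proof}
Write $s=s_n$, $\tl s=s_{n+1}$ and $\eps=\eps_n$, and note that
$V(100\tl s)\subset V_{10}$. Cutting products into blocks of length at most $M$
and using (b), we get $A_k\circ f^i=O^*(1)$ in $V_2$ for $i,k\le4M$. So
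\eqref{eq:tangent} gives $A_kG'=(G\circ f^k)'+O^*(\eps)$ in $V_2$ for $k\le4M$.
Since $A_k=(A_{k-M}\circ f^M)A_M$, condition (c) now yields
\begin{equation}\label{eq:long}
A_k=\big((G\circ f^{k-M})'\circ f^M\big)\,\omega+O^*(\eps)
\quad\text{in }V_3,\qquad M\le k\le4M .
\end{equation}
The right-hand side is at most $8e^{n^2}s^{-2}+1$ in norm. Thus $|A_k|\le s^{-3}$
in $V_3$ for all $k\le4M$.

\medskip\noindent
\emph{The correction.}
Define in $V_2$
\[
h=\sum_{i<M}(A_{M-1-i}\circ f^{i+1})\,(E\circ f^i),\qquad
\gamma=(\omega\circ f)\,E .
\]
Both are $O^*(\eps)$, and both are $O(w^2)$ at the origin. A telescoping sum and
condition (c) give, in $V_3$,
\begin{equation}\label{eq:h}
E\circ f^M+(A_1\circ f^M)\,h-h\circ f=(A_M\circ f)\,E
=\gamma\cdot G'\circ f^{M+1}+O^*(\eps^2).
\end{equation}
Apply Lemma~\ref{lem:div} to $\gamma$. We obtain $\xi$ and $g$, defined in $V_3$
and of size $O^*(\eps)$. Next apply Proposition~\ref{prop:deform} to $g$ with
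$t=\tl s$. We obtain $Y=\id+O^*(\eps)$ and a model $\tl f$ of width $\tl s$ with
\[
\tl f=f+g+O^*(\eps^2)\quad\text{in }V(10\tl s).
\]
It is $e^{(n+1)^6}$-solvable, because $e^{n^6}\tl s^{\,-C}\le e^{(n+1)^6}$.
Finally, define in $V_3$
\[
\tl G=G\circ f^M+h+\xi\cdot G'\circ f^M .
\]
Then $\tl G(0)=0$, $|\tl G|\le4-\tl s$, and \eqref{eq:close} holds.

\medskip\noindent
\emph{Condition (a).}
Expand $\tl E=H\circ\tl G-\tl G\circ\tl f$ to first order in $h$, $\xi$ and $g$.
Using $A_1G'=(G'\circ f)f'+O^*(\eps)$, we find that in $V(10\tl s)$
\begin{align*}
\tl E={}&E\circ f^M+(A_1\circ f^M)\,h-h\circ f\\
&+\big((f'\circ f^M)\,\xi-\xi\circ f-((f^M)'\circ f)\,g\big)\,G'\circ f^{M+1}
+O^*(\eps^2).
\end{align*}
By \eqref{eq:h} and \eqref{eq:div} the main terms cancel, so $\tl E=O^*(\eps^2)$
in $V(10\tl s)\supset\tl V(\tl s)$. At the origin $\tl G-G\circ f^M$ and
$\tl f-f$ are $O(w^2)$, and hence so is $\tl E$.

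\medskip\noindent
\emph{Condition (b).}
Let $\tl V_j=\tl V(\tl se^{-j(n+1)^2})$. We work in $\tl V_{1/2}$, with $k\le4M$.
By \eqref{eq:domains} for $\tl f$, the orbits in question stay in $\tl V(\tl s)$,
where $\tl f-f=O^*(\eps)$. Replace $\tl f$ by $f$ one iterate at a time, using
the bound on the derivatives of the iterates of $f$. This gives
$\tl f^k=f^k+O^*(\eps)$, and so $\tl G\circ\tl f^k=G\circ f^{M+k}+O^*(\eps)$. By
\eqref{eq:perturb},
\begin{equation}\label{eq:cocycle}
\tl A_k=A_k\circ f^M+O^*(\eps)\quad\text{in }\tl V_{1/2}.
\end{equation}
In particular, $|\tl A_k|\le s^{-3}+1\le\tl s^{\,-3}$.

\medskip\noindent
\emph{Condition (c).}
Put $F=\tl f^{2M}$ and $\omega_1=\omega\circ f^M$. By \eqref{eq:cocycle} and
\eqref{eq:long} with $k=2M$, and since $\tl G'=(G\circ f^M)'+O^*(\eps)$,
\[
\tl A_{2M}=(\tl G'\circ F)\,\omega_1+Q\quad\text{in }\tl V_{1/2},
\qquad Q=O^*(\eps).
\]
Doubling the time squares this error. Indeed, for $w\in\tl V_1$ the points
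$\tl f^k(w)$, $k\le4M$, lie in $\tl V_{1/2}$. So \eqref{eq:tangent} for the new
pair shows that $\tl A_{2M}\tl G'=(\tl G\circ F)'+O^*(\eps^2)$ at the point
$F(w)$. Hence in $\tl V_1$
\begin{align*}
\tl A_{4M}&=\big((\tl A_{2M}\tl G')\circ F\big)\,\omega_1+(\tl A_{2M}\circ F)\,Q\\
&=(\tl G'\circ F^2)\big((F'\circ F)\,\omega_1+(\omega_1\circ F)\,Q\big)+O^*(\eps^2).
\end{align*}
The row vector $\tl\omega=(F'\circ F)\,\omega_1+(\omega_1\circ F)\,Q$ satisfies
$|\tl\omega|\le e^{(n+1)^2}/s+1\le1/\tl s$. This proves (c).
\end{proof}

To start the induction, fix a large $n_0=n_0(\theta)$ and take
\[
f=P,\qquad G(w)=(w,0),\qquad M=1,\qquad \omega(w)=(\lambda+2w,\ 2w).
\]
Then $E=(0,-\mu w^2/\lambda)$ and $A_1-(G'\circ f)\,\omega=O(|\mu|)$. So there is
$\delta>0$ such that this is an approximate solution of order $n_0$ whenever
$|\mu|<\delta$. For such $\mu$, Proposition~\ref{prop:step} produces approximate
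solutions $(f_n,G_n,M_n)$ of all orders $n\ge n_0$.

\subsection{Construction of an invariant disk}
Let $\chi_n=X_n\circ\psi$ and $m_n=\sum_{n_0\le l<n}M_l$, and define
\[
\phi_n(z)=G_n\big(\chi_n(\lambda^{-m_n}z)\big),\qquad z\in\overline\D .
\]
These maps are continuous in $\overline\D$ and holomorphic in $\D$. By
\eqref{eq:close}, $\phi_{n+1}=\phi_n+O^*(\eps_n)$. So they converge uniformly to
a map $\phi$, and $\phi=\phi_n+O^*(\eps_n)$. We have $\phi(0)=0$, and condition
(a) gives $H(\phi(z))=\phi(\lambda z)$. As $n_0$ is large, $\phi$ is close to
$\phi_{n_0}=(\psi,0)$, and hence $\phi'(0)\ne0$.

Suppose that $\phi(z)=\phi(z')$ with $z,z'\in\overline\D$. Then
$\phi(\zeta z)=\phi(\zeta z')$ for $\zeta=\lambda^k$, $k\ge0$. By continuity this
holds for all $|\zeta|=1$, and by the maximum principle for all $|\zeta|\le1$.
Differentiating at $\zeta=0$ gives $z=z'$. This proves (I).

Suppose next that $\phi$ is of class $C^1$ on the unit circle, and let $\dot\phi$
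be its derivative with respect to the angle. Then
$DH^k(\phi(z))\,\dot\phi(z)=\dot\phi(\lambda^kz)$. The zero set of $\dot\phi$ is
closed and forward invariant, and it is not the whole circle, so it is empty.
Therefore
\begin{equation}\label{eq:lower}
|DH^k(\phi(z))|\ge\frac{\min|\dot\phi|}{\max|\dot\phi|}>0
\qquad\text{for all }k\ge0,\ |z|=1 .
\end{equation}
On the other hand, consider the approximate solution $(f,G,M)$ of order $n$.
Since $f'(c_0)=0$, we have $A_1(c_0)G'(c_0)=E'(c_0)=O^*(\eps_n)$. By (c),
\[
A_{M+1}(c_M)=A_1(c_0)\,G'(c_0)\,\omega(c_M)+O^*(\eps_n)=O^*(\eps_n).
\]
For $z=\lambda^{m_n-M}$ we have
$H^j(\phi(z))=\phi(\lambda^jz)=G(f^j(c_M))+O^*(\eps_n)$ for all $j\ge0$. So
\eqref{eq:perturb} gives $DH^{M+1}(\phi(z))=O^*(\eps_n)$. For large $n$ this
contradicts \eqref{eq:lower}, and (II) follows.

\subsection{The disk $\phi(\D)$ is the Siegel disk}
The zero set of $\phi'$ in $\D$ is discrete, is invariant under the rotation, and
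does not contain $0$. Hence it is empty, and there is a holomorphic map
$e:\D\to\C^2$ with $\det(\phi',e)=1$. For every $r<1$, the map
$(z,u)\mapsto\phi(z)+u\,e(z)$ is a chart near $\overline{\D_r}\times\{0\}$. Since
$H$ has Jacobian $\lambda\mu$, in this chart it takes the form
\[
(z,u)\mapsto\big(\lambda z+O(u),\ \mu u+O(u^2)\big).
\]
If $|z|<r$ and $u$ is small enough, then along the orbit $u$ decays
geometrically, and $|z|$ changes in total by $O(u)$. So the orbit never leaves
the chart. Thus $\phi(\D)$ lies in the interior of $K^+$. Being connected and
containing the fixed point, it lies in the Siegel cylinder.

The holomorphic map $\Phi^{-1}\circ\phi:\D\to\D\times\C$ intertwines
$z\mapsto\lambda z$ with $(x,y)\mapsto(\lambda x,\mu y)$. Comparing Taylor
coefficients, we get
\[
\phi(z)=\Phi(\alpha z,0)\qquad\text{with }0<|\alpha|\le1 .
\]
If $|\alpha|<1$, then $\phi$ extends holomorphically across the unit circle,
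contrary to (II). So $|\alpha|=1$ and $\Delta=\phi(\D)$. Since $\phi$ is
continuous and injective on $\overline\D$, the boundary
$\partial\Delta=\phi(\partial\D)$ is a Jordan curve. This proves (III) and
completes the proof of Theorem~\ref{thm:C}. \qed

\end{document}
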